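# The Integer Quantum Hall Effect in the Weak Coupling Limit of the Magnetic Anderson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on $\mathbb Z^2$ in a weak magnetic field $B$. The disorder strength may be of order $\sqrt B$, which exceeds the Landau level spacing by an unbounded factor. We prove localization and exactly quantized Hall plateaus whenever $\omega_c\tau$ stays above $\pi/2$, where $\omega_c$ is the cyclotron frequency and $\tau$ is the golden rule scattering time. The density of states converges to Ando's law, whose gaps close exactly at this threshold.

## 1. Introduction

An electron on the square lattice, in a uniform magnetic field and a random potential, has the Hamiltonian

$$H=H_B+\lambda V,\qquad H_B=-(U_1+U_1^*+U_2+U_2^*) \tag{1.1}$$

on $\ell^2(\mathbb Z^2)$. Here $(U_1\psi)(x)=\psi(x+e_1)$ and $(U_2\psi)(x)=e^{iBx_1}\psi(x+e_2)$.

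For small $B$ the spectrum of $H_B$ forms Landau levels with spacing $\omega_c\sim B$. The potential scatters the electron at a rate $1/\tau\sim\lambda^2$. Physically, the Landau levels are resolved when $\omega_c\tau\gtrsim1$. The natural scaling for the quantum Hall effect is therefore

$$\lambda^2\sim B . \tag{1.2}$$

In this regime $\lambda\gg\omega_c$, and the potential cannot be treated as a small perturbation in norm.

The Hall conductance is known to be an integer whenever the Fermi energy lies in a region of localization; see Bellissard, van Elst and Schulz-Baldes [BES] and Aizenman and Graf [AG]. Localization between Landau levels was proved in the continuum by Combes and Hislop [CH] and Wang [W]. Germinet, Klein and Schenker [GKS1, GKS2] proved delocalization between the plateaus. Becker and Han [BH] treated the lattice model at weak field. These results concern a potential whose typical size is small compared with the Landau spacing. We know of no earlier result on plateaus with $\lambda/B\to\infty$.

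In the regime (1.2), the physics literature uses the self-consistent Born approximation of Ando and Uemura [AU, An], which discards all crossing graphs. It predicts that gaps open at $\omega_c\tau=\pi/2$. The approximation is exact for a freely independent potential [NS]. For the Anderson model at zero field, Black, Drogin and Hernández [BDH] justified it down to $\operatorname{Im}z=\lambda^{2+\kappa}$. Elgart [El] used a renormalized expansion to prove localization just below the band in three dimensions.

Our aim is to show that the gaps predicted by this approximation are Hall plateaus of (1.1), on the infinite lattice and at real energies. The guiding idea comes from Erdős and Yau [EY]. At the kinetic scale, a single crossing makes a graph small, because of an integral with three resolvent denominators. We prove a magnetic version of that estimate. We then use the intrinsic freeness theorems of Bandeira, Boedihardjo and van Handel [BBH] and Brailovskaya and van Handel [BvH] to pass from one crossing to the whole spectrum. Unlike in [EY], nested graphs contribute to leading order, and they are summed exactly.

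### 1.2 Notations

We write $T(x,y)$ for the kernel of $T$, and $|T|=(T^*T)^{1/2}$. On $\ell^2(\mathbb Z^2;\mathbb C^r)$ the kernel is an $r\times r$ block. An operator is *covariant* if it commutes with the magnetic translations (the ordinary ones if $B=0$). In that case $T(x,x)=T(0,0)$ and $\|T(x,y)\|=\|T(x-y,0)\|$.

The Hall conductance of a Fermi projection $P$, such as $P_E=\mathbf 1(H<E)$, is

$$\sigma_H(P)=2\pi i\,\mathbf E\operatorname{tr}\big(P[[x_1,P],[x_2,P]]\big)(0,0).$$

We orient the axes so that Středa's formula in Section 2.1 has a plus sign. By [BES],

$$\sum_x|x|^2\,\mathbf E\|P(x,0)\|^2<\infty\quad\Longrightarrow\quad\sigma_H(P)\in\mathbb Z . \tag{1.3}$$

Let $e(p)=-2\cos p_1-2\cos p_2$ and $N_0(E)=(2\pi)^{-2}|\{p:e(p)\le E\}|$. Put

$$\rho=N_0',\qquad \Delta(z)=\mathrm{p.v.}\int\frac{\rho(t)\,dt}{t-z}.$$

The density $\rho$ is smooth and positive on $(-4,0)$. Define $z_t$ by $N_0(z_t)=tB/2\pi$. For an integer $n$, set

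$$\omega_n=\frac{B}{2\pi\rho(z_n)},\qquad \frac1{\tau_n}=2\pi\lambda^2\rho(z_n),\qquad \beta_n=\frac{\pi}{2\omega_n\tau_n},\qquad E_n=z_n-\lambda^2\Delta(z_n).$$

Thus $\omega_n$ is the cyclotron frequency, and $E_n$ is the shifted center of the $n$-th Landau gap. For $0\le\beta\le1$ let

$$w(\beta)=\frac1\pi\Big(\arccos\sqrt\beta-\sqrt{\beta(1-\beta)}\Big).$$

This function decreases from $w(0)=1/2$ to $w(1)=0$.

### 1.3 Main Result

*Assumption on the potential.* The variables $V_x$ are independent and identically distributed, with mean $0$, variance $1$, and a bounded density of compact support.

**Theorem 1.1.** *Fix a compact interval $I\subset(-4,0)$ and $\varepsilon>0$. There is $B_0>0$ with the following property. Let $0<B\le B_0$ and $\lambda>0$. Let $n$ be an integer with $z_n\in I$ and $\omega_n\tau_n>\pi/2$, and put*

$$J_n=\big\{E:\ |E-E_n|<(w(\beta_n)-\varepsilon)\,\omega_n\big\}.$$

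*(i) $H$ is dynamically localized in $J_n$: for some $C_B,\mu_B>0$,*

$$\mathbf E\sup_t\big|\big(e^{-itH}\mathbf 1_{J_n}(H)\big)(x,y)\big|\le C_Be^{-\mu_B|x-y|}.$$

*(ii) $\sigma_H(P_E)=n$ for every $E\in J_n$.*

*(iii) If $n+1$ also satisfies the hypotheses and $J_n$, $J_{n+1}$ are nonempty, then localization breaks down between them: for every $q>2$,*

$$\sup_{E_n\le E\le E_{n+1}}\ \sum_x|x|^q\,\mathbf E|P_E(x,0)|^2=\infty .$$

If the support of $V_x$ is an interval and (1.2) holds, the almost sure spectrum contains $\operatorname{spec}H_B+\lambda\operatorname{supp}V_x\supset I$. The plateaus $J_n$ then consist of dense point spectrum.

The second theorem holds on both sides of the threshold. For $\beta>0$ and $\operatorname{Im}\nu>0$, let $\varphi(\nu)$ be the solution in the upper half plane of

$$\varphi=\nu+\frac\beta\pi\tan\pi\varphi . \tag{1.4}$$

It exists and is unique, because the second iterate of the right side maps the half plane into a compact subset of itself. Define *Ando's law* $\mu_\beta$ by

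$$\int\operatorname{Im}\frac1{t-\nu}\,d\mu_\beta(t)=\pi\operatorname{Im}\tan\pi\varphi(\nu).$$

**Theorem 1.2.** *Let $B\to0$, with $\lambda$ and $n$ varying so that $z_n\in I$ and $\beta_n\to\beta\in(0,\infty)$. Then the measures*

$$S\mapsto\frac{2\pi}B\,\mathbf E\,\mathbf 1_{E_n+\omega_nS}(H)(0,0)$$

*converge vaguely to $\mu_\beta$.*

*Remark.* The measure $\mu_\beta$ is the free convolution of $\sum_k\delta_{k+1/2}$ with a semicircle law (cf. [Bi]). Its gaps are the images under $\varphi\mapsto\varphi-\frac\beta\pi\tan\pi\varphi$ of the real intervals where $\cos^2\pi\varphi>\beta$. For $\beta<1$ these are the intervals $(k-w(\beta),k+w(\beta))$, $k\in\mathbb Z$. For $\beta\ge1$ there are none.

Theorem 1.1 therefore reaches every gap of the limiting density of states, up to the margin $\varepsilon$. We make no claim about localization inside the support of $\mu_\beta$. Physically it is expected there too, away from critical energies, on much longer scales.

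The same proof shows that disorder can create a nonzero Hall conductance at zero field; see Section 6.

*Convention.* Constants $C,c>0$ may depend on the law of $V_x$ and on the fixed parameters of the statement being proved. They do not depend on $B$, $\lambda$, $n$, or the small parameter $\delta$ below.

## 2. Outline of the Proof

### 2.1 The clean operator

Let $N_B(z)=\mathbf 1(H_B<z)(0,0)$. We use the Bohr–Sommerfeld description of Harper's operator, due to Helffer and Sjöstrand [HS1, HS2] and based on [HR]. For every compact $I'\subset(-4,0)$ and all small $B$,

$$\operatorname{spec}H_B\cap I'\subset\bigcup_{k\in\mathbb Z+1/2}[z_k-CB^2,\,z_k+CB^2],\qquad N_B(z_n)=\frac{nB}{2\pi}\quad(z_n\in I'). \tag{2.1}$$

In a gap, Středa's formula [St] states that $2\pi\,\partial_BN_B(z)=\sigma_H(\mathbf 1(H_B<z))$. Together with (2.1), it gives

$$\sigma_H(\mathbf 1(H_B<z_n))=n . \tag{2.2}$$

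In the next two lemmas we write

$$z=z_n\in I,\qquad \zeta=z+\omega_n\varphi,\qquad M=(H_B-\zeta)^{-1},\qquad m(\zeta)=M(0,0),$$

where $\varphi$ ranges over a fixed compact subset of $\mathbb C\setminus(\mathbb Z+\frac12)$.

**Lemma 2.1.** *Uniformly as $B\to0$,*

$$m(\zeta)=\Delta(z)+\pi\rho(z)\tan\pi\varphi+o(1).$$

*Moreover $|t-\zeta|\ge c(|t-z|+B)$ for $t\in\operatorname{spec}H_B$, and*

$$|M|(0,0)\le C|\log B|,\qquad (M^*M)(0,0)\le C/B .$$

The proof is in the Appendix. The main estimate on the clean operator is the following.

**Lemma 2.2 (crossing estimate).** *For small $B$,*

$$\sum_x\big||M|(x,0)\big|^3\le B^{-1+1/40}.$$

In the crossing pairing $xyxy$, three resolvents connect $x$ to $y$. Its relative size is bounded by $\lambda^4\|M\|$ times a cubic sum of this kind. For a translation invariant resolvent, the sum is the position space counterpart of the three denominator integral in [EY, Section 3.3]. Lemma 2.1 alone bounds it by $CB^{-1}|\log B|$, which gives no smallness when $\lambda^2\sim B$.

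### 2.2 The renormalized operator

We state the remaining lemmas in a general form. Fix $r$ and $A\ge2$. Let $\delta$ be small depending on $r$, $A$ and the law of $V_x$, and put $\Lambda=|\log\delta|$.

Let $K$ be a covariant, normal, invertible operator on $\ell^2(\mathbb Z^2;\mathbb C^r)$, with $K(x,y)=0$ for $|x-y|_1>1$. Put $M=K^{-1}$. We call $(K,\lambda)$ *admissible* if $\lambda\ge0$ and

$$\lambda^2\le A\delta,\qquad\|K\|\le A,\qquad\|M\|\le A/\delta,\qquad\big\||M|(0,0)\big\|\le A\Lambda, \tag{A1}$$

$$\lambda^2\|(M^*M)(0,0)\|\le1-1/A, \tag{A2}$$

$$\sum_x\big\||M|(x,0)\big\|^3\le\delta^{-1+1/40}. \tag{A3}$$

These conditions persist when $\lambda$ decreases. Define

$$H_K=K+\lambda^2M(0,0)+\lambda V,$$

where $V$ acts as a scalar on each fiber. Then $M$ is the self-consistent Born approximation to $H_K^{-1}$.

Let $L=\lceil\delta^{-3}\rceil$, let $\chi$ be the indicator of $Q=\{|x|_\infty\le L\}$, and put

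$$W=\chi\big(\lambda^2M(0,0)+\lambda V\big)\chi .$$

**Lemma 2.3.** *Let $(K,\lambda)$ be admissible. There is an event $\mathcal G$ of probability at least $1-e^{-\Lambda^2}$ on which $K+W$ is invertible and $\|(K+W)^{-1}\|\le\delta^{-2}$. Moreover,*

$$\big\|\mathbf E\big[\mathbf 1_{\mathcal G}(K+W)^{-1}(0,0)\big]-M(0,0)\big\|\le\delta^{c}.$$

**Lemma 2.4.** *Let $(K,\lambda)$ be admissible and $K=K^*$. Put $s=1/(5r)$. There are $C_\delta,\mu_\delta>0$, independent of the admissible pair, such that*

$$\sup_{\eta\in\mathbb R\setminus\{0\}}\mathbf E\|(H_K-i\eta)^{-1}(x,y)\|^s\le C_\delta e^{-\mu_\delta|x-y|}. \tag{2.3}$$

*Furthermore, $\sigma_H(\mathbf 1(H_K<0))=\sigma_H(\mathbf 1(K<0))$.*

**Lemma 2.5.** *Let $P_t$ be Fermi projections, with $t$ in an interval. Suppose that, for each $t_0$, almost surely $P_t\to P_{t_0}$ strongly as $t\to t_0$. Suppose also that $\sup_t\sum_x|x|^q\,\mathbf E\|P_t(x,0)\|^2<\infty$ for some $q>2$. Then $\sigma_H(P_t)$ is constant.*

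We will use the Combes–Thomas bound in the following form. If $T$ has only on-site terms and nearest neighbor terms, the latter bounded by $A$, then

$$\|T^{-1}\|\le\delta^{-2}\quad\Longrightarrow\quad\|T^{-1}(x,y)\|\le2\delta^{-2}e^{-c\delta^2|x-y|}. \tag{2.4}$$

Indeed, conjugation by $e^{\mu|\cdot-y|}$ changes $T$ by $O(\mu)$ in norm.

### 2.3 Proof of the theorems

*Proof of Theorem 1.1.* Write $\beta=\beta_n$ and $\omega=\omega_n$. Take $\delta=B$, $r=1$ and $K=H_B-\zeta$. Since $\pi\lambda^2\rho(z)=\beta\omega/\pi$, Lemma 2.1 gives $H_K=H-E(\varphi)$ with

$$E(\varphi)=\zeta-\lambda^2m(\zeta)=E_n+\omega\Big(\varphi-\frac\beta\pi\tan\pi\varphi+o(1)\Big). \tag{2.5}$$

We may assume $w(\beta)>\varepsilon$. Put $\varphi_*=\pi^{-1}\arccos\sqrt\beta$, and let $\varphi$ be real with $|\varphi|\le\varphi_*-\varepsilon/2$. Conditions (A1) and (A3) follow from Lemmas 2.1 and 2.2. Cauchy's formula lets us differentiate the asymptotics of Lemma 2.1, so

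$$\lambda^2M^2(0,0)=\lambda^2m'(\zeta)=\frac{\cos^2\pi\varphi_*}{\cos^2\pi\varphi}+o(1)\le\cos^2\frac{\pi\varepsilon}2+o(1).$$

Here we used $\cos(a-b)\cos b\ge\cos a$ for $0\le b\le a\le\pi/2$. This proves (A2), with $A$ depending only on $I$ and $\varepsilon$.

On $[0,\varphi_*]$, the odd function $\varphi-\frac\beta\pi\tan\pi\varphi$ has derivative in $[0,1]$, and its value at $\varphi_*$ is $w(\beta)$. By (2.5) and the intermediate value theorem, every $E\in J_n$ equals $E(\varphi)$ for one of our $\varphi$. Lemma 2.4 and (2.2) now give (ii).

For potentials with a bounded density, the left side of (i) is at most

$$C_B\liminf_{\eta\downarrow0}\int_{J_n}\mathbf E|(H-E-i\eta)^{-1}(x,y)|^s\,dE ;$$

see [AW, Chapter 7]. Thus (2.3) gives (i).

Finally, a fixed energy is almost surely not an eigenvalue, by (5.1) below. Hence $P_E$ is strongly continuous in the sense of Lemma 2.5. That lemma and (ii) give (iii). $\square$

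*Proof of Theorem 1.2.* Fix $\nu$ with $\operatorname{Im}\nu>0$. Take $\varphi=\varphi(\nu)$, $K=H_B-\zeta$ and $\delta=B$. By Lemma 2.1 and (1.4),

$$\lambda^2(M^*M)(0,0)=\lambda^2\frac{\operatorname{Im}m(\zeta)}{\operatorname{Im}\zeta}\longrightarrow1-\frac{\operatorname{Im}\nu}{\operatorname{Im}\varphi}<1 .$$

So $(K,\lambda)$ is admissible. By (2.5), $H_K=H-E_n-\omega_n\nu'$ with $\nu'\to\nu$. In particular $\|H_K^{-1}\|\le C/B$.

The operator $H_K-K-W$ is bounded and supported outside $Q$. On $\mathcal G$, the resolvent identity and (2.4) therefore give $H_K^{-1}(0,0)=(K+W)^{-1}(0,0)+o(1)$. The complement of $\mathcal G$ contributes $o(1)$ to the expectation. Lemma 2.3 yields

$$\mathbf E\,H_K^{-1}(0,0)=m(\zeta)+o(1).$$

Let $\mu^B$ be the measure in the theorem. Taking imaginary parts and dividing by $\rho(z)$, we obtain

$$\int\operatorname{Im}\frac1{t-\nu'}\,d\mu^B(t)\longrightarrow\pi\operatorname{Im}\tan\pi\varphi(\nu).$$

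The ratio of the Poisson kernels at $\nu'$ and $\nu$ tends to $1$ uniformly in $t$, so we may replace $\nu'$ by $\nu$. Convergence of the Poisson integrals at every $\nu$ implies vague convergence. $\square$

## 3. Estimate of the Crossing Term

We prove Lemma 2.2. Put $R=B^{-1/3}$, $\Lambda=|\log B|$ and $f(x)=|M|(x,0)$. Lemma 2.1, positivity of $|M|$ and covariance give

$$\|f\|_\infty\le C\Lambda,\qquad\|f\|_2^2\le C/B,\qquad\|(H_B-z)f\|_2\le C. \tag{3.1}$$

We first show that $f$ has few large values in any square of side $R$. The curvature of the Fermi curve then shows that such a sparse set carries little of the mass of $f$.

### 3.1 A local bound

**Lemma 3.1.** *For every $y$, $\ \sum_{|x-y|_1\le30R}|f(x)|^2\le CR\Lambda^2$.*

*Proof.* We use a positive commutator argument of Morawetz type. Define

$$c_j=U_j+U_j^*,\qquad v_j=-i(U_j-U_j^*),$$

$$a_j=\arctan\frac{x_j-y_j}R,\qquad\xi_j=\Big(1+\frac{(x_j-y_j)^2}{R^2}\Big)^{-1/2}.$$

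Since $U_1U_2=e^{iB}U_2U_1$, we have $\|[H_B,v_j]\|\le4B$. Taylor's formula gives

$$i[H_B,a_j]=R^{-1}\xi_j^2v_j+d_+U_j+d_-U_j^*,$$

with functions $|d_\pm|\le CR^{-2}\xi_j^2$. The commutator $[v_j,R^{-1}\xi_j^2]$ has the same form as the last two terms. Hence, for every $\psi$,

$$\langle\psi,i[H_B,a_jv_j]\psi\rangle=R^{-1}\|\xi_jv_j\psi\|^2+O\big(R^{-2}\|\psi\|\,\|\xi_jv_j\psi\|\big)+O\big(B\|\psi\|^2\big).$$

The left side has modulus at most $C\|\psi\|\,\|(H_B-z)\psi\|$. By the Schwarz inequality and $R^{-3}=B$,

$$\|\xi_jv_j\psi\|^2\le CR\Big(\|\psi\|\,\|(H_B-z)\psi\|+B\|\psi\|^2\Big). \tag{3.2}$$

Next, $v_j^2=4-c_j^2$ and $\|[c_1,c_2]\|\le4B$, so

$$H_B^3-16H_B=(c_1+3c_2)v_1^2+(c_2+3c_1)v_2^2+O(B).$$

Since $|z^3-16z|\ge c$ on $I$, every $u$ satisfies

$$\|u\|\le C\big(\|(H_B-z)u\|+\|v_1u\|+\|v_2u\|\big).$$

Apply this to $u=\xi\psi$, where $\xi=\xi_1\xi_2$. The commutators with $\xi$ contribute $O(R^{-1}\|\xi\psi\|)$ and are absorbed on the left. Together with (3.2), this gives

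$$\big\|\xi\,\mathbf 1(|H_B-z|\le t)\big\|^2\le CRt\qquad(B\le t\le16).$$

By Lemma 2.1, $|M|\le C\sum_tt^{-1}\mathbf 1(|H_B-z|\le t)$, where $t$ runs over the numbers $2^kB\le16$, $k\ge0$. Therefore $\|\xi|M|\xi\|\le CR\Lambda$, and

$$\|\xi f\|^2\le\|\xi|M|\xi\|\ |M|(0,0)\le CR\Lambda^2 .$$

Since $\xi\ge c$ on the set $|x-y|_1\le30R$, the lemma follows. $\square$

### 3.2 The set of large values

Let $\Omega=\{x:|f(x)|>R^{-1/10}\}$. By Lemma 3.1, each ball $|x-y|_1\le30R$ contains at most

$$\mathcal N=CR^{6/5}\Lambda^2$$

points of $\Omega$.

Choose a real Schwartz function $h$ with $h(0)=1$ and $\operatorname{supp}\hat h\subset[-\frac12,\frac12]$. Put $g(t)=h(R(t-z))$. Then $g^2(H_B)$ is an integral of the operators $e^{it(H_B-z)}$, $|t|\le R$, against a measure of bounded total variation. We need three bounds on its kernel.

First, the power series of the exponential and $\|H_B\|\le4$ give

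$$|g^2(H_B)(x,0)|\le Ce^{-|x|_1}\qquad(|x|_1\ge30R). \tag{3.3}$$

Second, let $H_0$ be the operator at $B=0$. We have $\|(H_B-H_0)\psi\|\le2B\|x_1\psi\|$ and $\|x_1e^{itH_0}|0\rangle\|\le2|t|$. Duhamel's formula gives

$$\big\|\big(g^2(H_B)-g^2(H_0)\big)|0\rangle\big\|_2\le CBR^2=C/R. \tag{3.4}$$

Third, the curves $e(p)=t$, for $t$ in a neighborhood of $I$, are smooth and have nonvanishing curvature. Indeed, the curvature is a nonzero multiple of

$$\cos p_1\sin^2p_2+\cos p_2\sin^2p_1=(\cos p_1+\cos p_2)(1-\cos p_1\cos p_2).$$

The coarea formula and stationary phase therefore give

$$|g^2(H_0)(x,0)|\le CR^{-1}(1+|x|)^{-1/2}+CR^{-10}. \tag{3.5}$$

The sum of $(1+|x|)^{-1/2}$ over any $\mathcal N$ lattice points is at most $C\mathcal N^{3/4}$. We use covariance, (3.3), (3.5), and the Schwarz inequality for the error (3.4). The Schur test gives

$$\|\mathbf 1_\Omega\,g(H_B)\|^2\le\sup_y\sum_{x\in\Omega}|g^2(H_B)(x,y)|\le CR^{-1}\big(\mathcal N^{3/4}+\mathcal N^{1/2}\big)\le CR^{-1/10}\Lambda^{3/2}.$$

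By (3.1), $\|(1-g(H_B))f\|^2\le CR^2=CR^{-1}B^{-1}$. Consequently

$$\|\mathbf 1_\Omega f\|^2\le CB^{-1}R^{-1/10}\Lambda^{3/2}.$$

Finally,

$$\sum_x|f(x)|^3\le R^{-1/10}\|f\|_2^2+\|f\|_\infty\|\mathbf 1_\Omega f\|^2\le C\Lambda^{5/2}B^{-1+1/30}.$$

This proves Lemma 2.2. $\square$

## 4. Comparison with the Noncrossing Model

This section proves Lemma 2.3.

### 4.1 Results on matrix series

Let $D_0,D_1,\dots$ be finitely many Hermitian matrices of size $\mathsf n$. Let $g_i$ be independent standard Gaussians, and let $s_i$ be a free semicircular family. Put

$$G=D_0+\sum_{i\ge1}g_iD_i,\qquad G_{\rm fr}=D_0+\sum_{i\ge1}D_i\otimes s_i .$$

Write $\mathbf E_0$ for the partial trace over the semicircular variables. With sums over $i\ge1$, define

$$\sigma^2=\Big\|\sum D_i^2\Big\|,\qquad \mathsf v^2=\sup_{\|Y\|_{HS}\le1}\sum|\operatorname{Tr}D_iY|^2,\qquad\sigma_*^2=\sup_{\|u\|=\|u'\|=1}\sum|\langle u,D_iu'\rangle|^2 .$$

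Then $\sigma_*\le\min(\sigma,\mathsf v)$. The following statements hold for all $t,\eta>0$, with universal constants.

**(F1)** [BBH, Sections 2.1 and 2.2]. With probability at least $1-e^{-t}$, the spectrum of $G$ lies within distance $C\{(\mathsf v\sigma)^{1/2}(\log\mathsf n)^{3/4}+\sigma_*t^{1/2}\}$ of the spectrum of $G_{\rm fr}$. Also,

$$\|\mathbf E(G-i\eta)^{-1}-\mathbf E_0(G_{\rm fr}-i\eta)^{-1}\|\le(\mathsf v\sigma)^2\eta^{-5}.$$

**(F2)** [BvH, Section 2.2]. Let $Y=D_0+\sum V_iD_i$, where the $V_i$ are independent with mean $0$ and variance $1$, and $\|V_iD_i\|\le R_*$. With probability at least $1-\mathsf ne^{-t}$, the spectra of $Y$ and $G$ have Hausdorff distance at most $C\{\sigma_*t^{1/2}+R_*^{1/3}\sigma^{2/3}t^{2/3}+R_*t\}$. Also,

$$\|\mathbf E(Y-i\eta)^{-1}-\mathbf E(G-i\eta)^{-1}\|\le C(R_*\sigma^2+R_*^3\log\mathsf n)\,\eta^{-4}.$$

**(F3)** [T], [BBH, Section 2.1]. If $D_0=0$, then $\|G_{\rm fr}\|\le2\sigma$ and $\mathbf P(\|G\|>\sigma\sqrt{2t})\le2\mathsf ne^{-t}$.

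### 4.2 Reduction to a finite matrix

Weighting the potential by square roots of the resolvent is also used in [BDH]. On $\ell^2(Q;\mathbb C^r)$ define

$$M_Q=\chi M\chi,\qquad b=(\chi|M|\chi)^{1/2},\qquad Z=b^{-1}M_Qb^{-1},\qquad X=1+Z\,bWb .$$

The operator $b^{-1}\chi|M|^{1/2}$ has norm one. By normality, $M=|M|^{1/2}J|M|^{1/2}$ with $J$ unitary. It follows that $\|Z\|\le1$, and that $b^{-1}\chi M$ and $M\chi b^{-1}$ have norm at most $\|M\|^{1/2}$.

We have $1+M_QW=bXb^{-1}$. If $X$ is invertible, then so is $K+W$, and

$$(K+W)^{-1}=M-(M\chi b^{-1})(bWb)X^{-1}(b^{-1}\chi M),\qquad\chi(K+W)^{-1}\chi=bX^{-1}Zb. \tag{4.1}$$

By (A1), $\|bWb\|\le C\delta^{-1/2}$ and $\|b^2(0,0)\|\le A\Lambda$. Thus Lemma 2.3 follows from (4.1) once we prove

$$\mathbf P(\mathcal G)\ge1-e^{-\Lambda^2},\qquad\big\|\mathbf E[\mathbf 1_{\mathcal G}X^{-1}]-1\big\|\le\delta^c,\qquad\mathcal G=\{\|X^{-1}\|\le C\Lambda\}, \tag{4.2}$$

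for a suitable constant $C$.

### 4.3 The noncrossing pairings

Let $X_{\rm fr}$ be obtained from $X$ by replacing $V_x$ with $s_x$. We use the Fock space realization, as in Lehner [Le]. Thus $s_x=\ell_x+\ell_x^*$, where $\ell_x^*\ell_y=\delta_{xy}$ and $\ell_x^*$ annihilates the vacuum. The map $\mathbf E_0$ is the vacuum expectation.

**Lemma 4.1.** *$\|X_{\rm fr}^{-1}\|\le C\Lambda$ and $\mathbf E_0X_{\rm fr}^{-1}=1$.*

*Proof.* Let $p_x$ be the projection on the fiber at $x$, and put $\Gamma=\lambda\sum_{x\in Q}p_x\otimes\ell_x$. For any matrix $Y$,

$$\Gamma^*Y\Gamma=\lambda^2\sum_xp_xYp_x .$$

In particular $\Gamma^*M_Q\Gamma=\lambda^2M(0,0)\chi$, which is the deterministic part of $W$. This gives the factorization

$$X_{\rm fr}=(1+Zb\Gamma^*b)(1+Zb\Gamma b).$$

The same identity, (A2) and normality show that $\|M_Q\Gamma\|^2$ and $\|\Gamma^*M_Q\|^2$ are at most $1-1/A$. Hence both factors are invertible, with

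$$(1+Zb\Gamma b)^{-1}=1-Zb\Gamma\,(1+M_Q\Gamma)^{-1}b,$$

$$(1+Zb\Gamma^*b)^{-1}=1-Zb\,(1+\Gamma^*M_Q)^{-1}\Gamma^*b .$$

By (A1), $\|b\Gamma\|^2\|b\|^2\le\lambda^2\||M|(0,0)\|\,\|M\|\le C\Lambda$. Each inverse therefore has norm at most $C\Lambda^{1/2}$.

The second inverse fixes vacuum vectors. The first differs from $1$ by an operator whose range is orthogonal to the vacuum vectors. Hence $\mathbf E_0X_{\rm fr}^{-1}=1$. $\square$

### 4.4 The crossing pairings

The random part of $bWb$ is $\sum_xV_xD_x$, where $D_x=\lambda\,bp_xb$. By (A1),

$$\sigma^2\le C\Lambda,\qquad R_*\le C\delta^{1/2}\Lambda .$$

The parameter $\mathsf v^2$ is the norm of the real Gram matrix

$$\mathcal T_{xy}=\operatorname{Tr}D_xD_y=\lambda^2\big\||M|(x,y)\big\|_{HS}^2 .$$

It need not be small, so (F1) cannot be applied directly. The crossing estimate shows that the large eigenvalues of $\mathcal T$ do little harm. Indeed, the Schur test, (A1) and (A3) give

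$$\Big\|\sum_{x,y}\mathcal T_{xy}D_xD_y\Big\|\le C\lambda^4\|b\|^2\sum_x\big\||M|(x,0)\big\|^3\le C\delta^{1/40}. \tag{4.3}$$

Let $o_i$ be a real orthonormal eigenbasis of $\mathcal T$, with eigenvalues $t_i\ge0$. Put $D_i'=\sum_xo_i(x)D_x$. Then

$$\operatorname{Tr}D_i'D_j'=t_i\delta_{ij},\qquad\sum_it_iD_i'^2=\sum_{x,y}\mathcal T_{xy}D_xD_y .$$

This orthogonal change of coefficients preserves the Gaussian and the semicircular model.

Call $i$ *good* if $t_i\le\delta^{1/80}$, and *bad* otherwise. The first identity bounds $\mathsf v$ for the good coefficients. The second identity and (4.3) bound $\sigma$ for the bad ones:

$$\mathsf v_{\rm good}^2\le\delta^{1/80},\qquad\sigma_{\rm bad}^2\le\delta^{-1/80}\cdot C\delta^{1/40}=C\delta^{1/80}. \tag{4.4}$$

For the full series it follows that $\sigma_*\le\mathsf v_{\rm good}+\sigma_{\rm bad}\le C\delta^{1/160}$.

We apply Section 4.1 to

$$\widetilde X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},$$

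which has size at most $\delta^{-7}$. Multiplying the coefficients by the contraction $Z$ and forming this block matrix increases each parameter by at most a factor $2$.

We pass from $\widetilde X$ to $\widetilde X_{\rm fr}$ in four steps:

1. Replace the $V_x$ by Gaussians, using (F2).
2. Remove the bad coefficients, using (F3).
3. Replace the good Gaussians by semicircular variables, using (F1).
4. Restore the bad coefficients in the semicircular model, using (F3).

Take $t=\Lambda^3$. By (4.4), each step moves the spectrum by at most $\delta^{1/320}\Lambda^C$, and the total exceptional probability is at most $e^{-\Lambda^2}$. By Lemma 4.1, the spectrum of $\widetilde X_{\rm fr}$ stays at distance at least $c/\Lambda$ from zero. This proves the first bound in (4.2).

For the second bound take $\eta=\delta^{1/1000}$. Along the same four steps, the expected resolvent at $i\eta$ changes by at most

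$$\Lambda^C\big(\delta^{1/2}\eta^{-4}+\delta^{1/160}\eta^{-2}+\delta^{1/80}\eta^{-5}\big)\le\delta^c .$$

On $\mathcal G$, and in the semicircular model, replacing $i\eta$ by $0$ costs at most $C\eta\Lambda^2$. The complement of $\mathcal G$ contributes at most $\eta^{-1}e^{-\Lambda^2}$. Taking the lower left block and using $\mathbf E_0X_{\rm fr}^{-1}=1$ completes the proof of (4.2), and of Lemma 2.3. $\square$

## 5. Localization and the Hall Conductance

### 5.1 Fractional moments

We prove (2.3) by a finite volume argument of the type introduced in [ASFH]. We give the details because the dependence on $\delta$ matters, and because a box has edge states at the energy considered.

If $\lambda\le\delta^2$, then $\|H_K-K\|\le C\delta^2$, and (2.3) follows from (A1) and (2.4). Assume from now on that $\lambda\ge\delta^2$.

For $S\subset\mathbb Z^2$, let $G_S$ be the resolvent at $i\eta$ of the restriction of $H_K$ to $S$. Put $G=G_{\mathbb Z^2}$, and let $\mathbf E_{x,y}$ denote integration over $V_x$ and $V_y$ only. The weak $L^1$ bound for resolvents of dissipative matrices [AENSS, Section 3] gives the standard estimate

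$$\mathbf E_{x,y}\|G_S(x,y)\|^t\le C\lambda^{-t}\qquad(0<t\le1/2). \tag{5.1}$$

We also need a reverse Hölder inequality. For any sites $u,u',x,y$,

$$\big(\mathbf E_{u,u'}\|G(x,y)\|^{2s}\big)^{1/2}\le C\,\mathbf E_{u,u'}\|G(x,y)\|^s. \tag{5.2}$$

To prove it, note that $V_u$ and $V_{u'}$ enter through a perturbation of rank at most $2r$. Each entry of $G(x,y)$ is therefore a ratio $p/q$ of polynomials of degree at most $2r$ in these variables.

Let $\|p\|$ be the supremum of $|p|$ on a fixed square containing the support of $(V_u,V_{u'})$. By the Remez inequality [BG], the part of this square where $|p|\le t\|p\|$ has measure at most $Ct^{1/(2r)}$. Since $2s<1/(2r)$, we obtain

$$\mathbf E_{u,u'}|p/q|^{2s}\le C\frac{\|p\|^{2s}}{\|q\|^{2s}},\qquad\mathbf E_{u,u'}|p/q|^s\ge c\frac{\|p\|^s}{\|q\|^s}.$$

These two bounds imply (5.2).

*The initial estimate.* Let $\partial Q$ be the set of neighboring pairs $(u,u')$ with $u\in Q$ and $u'\notin Q$. Put $\widehat G=(K+W-i\eta)^{-1}$. The operators $K+W$ and $H_K$ have the same restriction to $Q$, so

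$$G_Q(0,u)=\widehat G(0,u)+\sum_{(v,v')\in\partial Q}\widehat G(0,v')K(v',v)G_Q(v,u).$$

Since $K+W$ is self-adjoint, $\|\widehat G\|\le\delta^{-2}$ on $\mathcal G$ for every $\eta$. On $\mathcal G$ we use (2.4) and (5.1). On its complement we use the Schwarz inequality and (5.1). This gives

$$a:=\max_{|u|_\infty=L}\mathbf E\|G_Q(0,u)\|^s\le\delta^{-C}\big(e^{-c/\delta}+e^{-\Lambda^2/2}\big). \tag{5.3}$$

*The iteration.* Let $Q^+=\{|x|_\infty\le L+1\}$ and $S=\mathbb Z^2\setminus Q^+$. For $y\in S$, two resolvent identities give

$$G(0,y)=\sum_{(u,u')\in\partial Q}\ \sum_{(v,v')\in\partial Q^+}G_Q(0,u)K(u,u')\,G(u',v)\,K(v,v')G_S(v',y).$$

The sites $u'$ and $v$ lie in $Q^+\setminus Q$. The resolvents $G_Q$ and $G_S$ are independent of each other and of the potential in that layer. Put $\Theta(x,y)=\mathbf E\|G(x,y)\|^s$. By (5.1),

$$\Theta(0,y)\le CL^2\lambda^{-s}a\,\max_{v'}\mathbf E\|G_S(v',y)\|^s .$$

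We return to the full resolvent through

$$G_S(v',y)=G(v',y)+\sum_{(u,u')\in\partial Q^+}G_S(v',u')K(u',u)G(u,y).$$

In each summand, integrate first over $V_{v'}$ and $V_{u'}$. The Schwarz inequality, (5.1) and (5.2) give

$$\mathbf E\big[\|G_S(v',u')\|^s\|G(u,y)\|^s\big]\le C\lambda^{-s}\Theta(u,y).$$

Combining these bounds with (5.3) and covariance, we find for $|x-y|_\infty>L+1$ that

$$\Theta(x,y)\le CL^3\lambda^{-2s}a\max_{|u-x|_\infty\le L+2}\Theta(u,y)\le\frac12\max_{|u-x|_\infty\le L+2}\Theta(u,y).$$

By (5.1), $\Theta\le C\delta^{-2s}$. Iteration proves (2.3).

### 5.2 The value of the conductance

*Proof of Lemma 2.5.* Consider the trace $\mathcal E(T)=\mathbf E\operatorname{tr}T(0,0)$ on the algebra of covariant random operators. Its $L^2$ norm is given by $\mathcal E(T^*T)=\sum_x\mathbf E\|T(x,0)\|_{HS}^2$.

Strong continuity and dominated convergence show that $P_t$ is continuous in this norm. The uniform moment of order $q>2$ controls the tail of the sum over $x$, so $[x_j,P_t]$ is continuous in this norm as well. Since $\|P_t\|\le1$, the noncommutative Hölder inequality shows that $\sigma_H(P_t)$ is continuous. By (1.3) it is an integer, hence constant. $\square$

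*End of the proof of Lemma 2.4.* Let $P=\mathbf 1(H_K<0)$. By (2.3) and Fatou's lemma, $0$ is almost surely not an eigenvalue. Hence, for $x\ne y$,

$$P(x,y)=-\frac1{2\pi}\int_{\mathbb R}(H_K-i\eta)^{-1}(x,y)\,d\eta .$$

For bounded $\eta$, use $\|G(x,y)\|\le|\eta|^{s-1}\|G(x,y)\|^s$ and (2.3), as in [AG]. For large $\eta$, the Neumann series gives $\|G(x,y)\|\le(C/|\eta|)^{1+|x-y|_1}$. Thus $\mathbf E\|P(x,y)\|$ decays exponentially, uniformly over admissible pairs with the given $\delta$. Since $\|P(x,y)\|\le1$, so does $\mathbf E\|P(x,y)\|^2$.

Now keep $K$ fixed and consider the path

$$K+t^2M(0,0)+tV,\qquad0\le t\le\lambda .$$

Every pair $(K,t)$ is admissible. The path is norm continuous, and for each $t$ the energy $0$ is almost surely not an eigenvalue. Its Fermi projections therefore satisfy the hypotheses of Lemma 2.5. The two ends of the path have the same Hall conductance. $\square$

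This completes the proofs of Theorems 1.1 and 1.2, apart from Lemma 2.1.

## 6. The Topological Anderson Insulator

Li, Chu, Jain and Shen [LCJS] observed numerically that disorder can turn a trivial insulator into a topological one. Groth et al. [G] explained this by the Born approximation, and Bal and Dang [BD] obtained an analogue by homogenization. Lemma 2.4 proves the effect for an independent lattice potential.

Let $\gamma_1,\gamma_2,\gamma_3$ be the Pauli matrices. Let $K_\mu$ on $\ell^2(\mathbb Z^2;\mathbb C^2)$ have the symbol $d_\mu(p)\cdot\gamma$, where

$$d_\mu(p)=(\sin p_1,\ \sin p_2,\ \mu+2-\cos p_1-\cos p_2).$$

Up to sign, its Hall conductance at zero energy is the degree of $d_\mu/|d_\mu|$. This is $0$ for $\mu>0$ and $\pm1$ for $-2<\mu<0$. Put

$$\kappa(\mu)=\int\frac{d_{\mu,3}(p)}{|d_\mu(p)|^2}\,\frac{dp}{(2\pi)^2}.$$

Note that $0<\kappa(0)<\infty$.

**Theorem 6.1.** *Fix $t>0$ with $t\ne\kappa(0)$, and let $\lambda$ be small. Then $K_{t\lambda^2}+\lambda V$ satisfies the localization bound (2.3) at zero energy. Its Hall conductance is $0$ if $t>\kappa(0)$ and $\pm1$ if $t<\kappa(0)$. In both cases the clean operator $K_{t\lambda^2}$ has Hall conductance $0$.*

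*Proof.* For small $\mu$ we have $|d_\mu(p)|^2\ge c(\mu^2+|p|^2)$ on $[-\pi,\pi]^2$. The integrand defining $\kappa$ is then bounded by $C/|p|$, so $\kappa$ is continuous near $0$. By the intermediate value theorem, the equation $\mu+\lambda^2\kappa(\mu)=t\lambda^2$ has a solution

$$\mu=(t-\kappa(0)+o(1))\lambda^2 .$$

Take $K=K_\mu$ and $\delta=\lambda^2$. By parity, $M(0,0)=\kappa(\mu)\gamma_3$. Hence $H_K=K_{t\lambda^2}+\lambda V$.

The symbol of $|M|$ is $|d_\mu|^{-1}$, which is bounded in $L^{3/2}$ uniformly in $\mu$. This gives (A1), and also (A3) by the Hausdorff–Young inequality. Finally $\lambda^2\|M^2(0,0)\|\le C\lambda^2|\log\lambda|$, which gives (A2). Lemma 2.4 applies. $\square$

## Appendix

*Proof of Lemma 2.1.* By (2.1), the spectrum near $z$ consists of clusters of weight $B/2\pi$ located at

$$z+\omega_nk+O(k^2B^2),\qquad k\in\mathbb Z+\tfrac12 .$$

This gives the lower bound on $|t-\zeta|$. It also shows that $[z-t,z+t]$ has $dN_B$-measure at most $Ct$ for $t\ge B$. A dyadic sum gives the bounds on $|M|(0,0)$ and $(M^*M)(0,0)$.

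For the asymptotics, fix a small $\theta>0$ and put $k_0=\lfloor\theta/B\rfloor$. Split the integral $m(\zeta)=\int(t-\zeta)^{-1}dN_B(t)$ at $z_{n\pm k_0}$.

As $B\to0$, the moments of $dN_B$ converge to those of $\rho(t)\,dt$. Since $\rho$ is smooth near $I$, the outer part equals $\Delta(z)+O(\theta)+o(1)$.

Since $B/2\pi=\rho(z)\omega_n$, the inner part equals

$$\rho(z)\sum_{k\in\mathbb Z+1/2,\ |k|<k_0}\Big(\frac1{k-\varphi}+O(B)\Big)=\pi\rho(z)\tan\pi\varphi+O(\theta)+o(1).$$

All errors are uniform in $z$ and $\varphi$. Let $B\to0$ and then $\theta\to0$. $\square$
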